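\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\uuu}{\mathfrak{u}}
\newcommand{\md}{\mathfrak{d}}
\newcommand{\AF}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Sieg}{\mathcal{S}}
\newcommand{\stds}{\mathcal{P}}
\newcommand{\bs}{\backslash}
\newcommand{\iii}{{\rm i}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
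\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sprod}[2]{\langle#1,#2\rangle}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On the growth and the order of Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a quantitative form of the meromorphic continuation of Eisenstein series, for any reductive group over a number field and any inducing automorphic form.

Outside a thin neighborhood of its singularities, an Eisenstein series grows at most polynomially in the imaginary part of the spectral parameter and at most exponentially in the real part. It is a quotient of entire functions of order strictly less than $d+1$, where $d$ is the largest dimension over $\Q$ of the unipotent radical of a maximal parabolic subgroup. This improves the bounds of M\"uller.

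Neither genericity nor functoriality is used.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An Eisenstein series $E(\varphi,\lambda)$ on a reductive group $G$ is given by a convergent sum only when $\Re\lambda$ lies deep in the positive chamber, and most applications take place elsewhere. Its meromorphic continuation is due to Selberg and Langlands \cite{La1} for square-integrable $\varphi$, and follows in general from a theorem of Franke \cite{Fr}. Bernstein and Lapid \cite{BL} found a direct proof for an arbitrary automorphic form $\varphi$. It also yields the functional equations, and shows that the singularities lie on root hyperplanes. Their theorem does not say how many such hyperplanes there are, or how large the series is between them. They name the finiteness of the order as a property that their method does not reach.

For general groups, what is known about these questions is due to M\"uller. View $G$ as a group over $\Q$ and let $n$ be the dimension of its symmetric space. Rank one cuspidal Eisenstein series have order at most $n+2$ \cite{M1}, and the intertwining operators attached to the discrete spectrum have order at most $\dim G+1$ \cite{M2}. The order is expected to be one (cf.\ \cite{M3}). Bounds of that strength have been obtained in cases where the $L$-functions in the constant term are well understood. See Gelbart--Shahidi \cite{GS} and Gelbart--Lapid \cite{GL} for generic cusp forms, and Finis--Lapid \cite{FL1} for inner forms of $\GL_r$, quasi-split classical groups and $G_2$. The polynomial bounds for Eisenstein series on $\GL_r$ in \cite{Lap,Ch,Bo} also rest on $L$-functions. No such information is available for, say, a non-generic cusp form on the Levi subgroup of type $E_7$ in $E_8$.

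We prove two results, for all $G$ and all $\varphi$. The first is the estimate
\[
\abs{E(g,\varphi,\lambda)}\ll(2+\abs\lambda)^A\norm g^{A(1+\abs{\Re\lambda})},
\]
valid on the whole parameter space outside a thin union of root hyperplanes. This is the type of bound that one would deduce from the standard conjectures on poles and functional equations of $L$-functions. The bounds on the order quoted above give only the exponential of a large power of $\abs\lambda$, even in a vertical strip.

The second result is that the number of singular hyperplanes meeting a ball of radius $T$ about the origin is $O(T^{d+1-\vartheta})$, and that $E(\varphi,\lambda)$ has order at most $d+1-\vartheta$. Here $d$ is the largest dimension of the unipotent radical of a maximal parabolic subgroup, so that $d+1\le n$, and $\vartheta>0$ depends only on $G$. For split $E_8$ over $\Q$, the exponents $130$ and $249$ are both replaced by a number less than $107$. For cusp forms on $E_7$ the exponent is less than $58$.

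We do not prove that the order is one. We do obtain the expected count, $O(T\log T)$, for the singularities that stay away from finitely many real hyperplanes. It is only the singularities accumulating along these hyperplanes that could make the order larger.

Several ingredients are borrowed. The factorization of the scattering determinant, and the count of its zeros weighted by their real parts, go back to Selberg \cite{Se}; the factorization was used in higher rank in \cite{M1}. Our lower bound for Blaschke products is a local version of an estimate of Hayman \cite{Ha}. Pointwise bounds are deduced from truncated inner products as in \cite{Lap}. The amplifier is modeled on that of Iwaniec--Sarnak \cite{IS}. The closest precedent for the way it is used is the work of Finis--Lapid \cite{FL2}. For Chevalley groups, they combine amplification with the positivity of the truncated trace to show that the spherical non-cuspidal spectrum contributes a power less than the main term $T^n$ of the Weyl law. Here we isolate a single line in the continuous spectrum by a non-spherical test function adapted to one vector, in the spirit of the orbit method \cite{NV}. This is what replaces $n$ by $d+1$. In contrast with \cite{BL}, we make free use of spectral theory, including Franke's theorem.

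The main result is stated in \S\ref{sec: prelim}, and the difficulty is explained for $\SL_2$ in \S\ref{sec: SL2}. In \S\ref{sec: rankone} we set up the rank one intertwining operators. Their poles are counted in \S\ref{sec: count}, which is the core of the paper, and their size is estimated in \S\ref{sec: size}. The proof is completed in \S\ref{sec: conclusion}. Statements are referred to by the number of their subsection.

\section{Preliminaries and statement of main result}\label{sec: prelim}

\subsection{General notation}
Let $G$ be a connected reductive group over a number field, with at least one proper parabolic subgroup. By restriction of scalars we assume that the field is $\Q$. All dimensions are taken over $\Q$.

We follow the notation of \cite{BL} and \cite{MW}. Thus $\stds$ is the set of standard parabolic subgroups $P=M_P\ltimes U_P$, $\K=\K_\infty\prod_p\K_p$ is a maximal compact subgroup of $G(\A)$ in good position, and $\X=G(\Q)\bs G(\A)$. To $P\in\stds$ are attached the map $H_P:G(\A)\to\aaa_P$, the central subgroup $A_P\simeq\aaa_P$ of $M_P(\R)$, the sets $\Delta_P\subset\Phi_P$ of simple and of indivisible roots, and the space $\AF_P$ of ($\K$-finite) automorphic forms on $U_P(\A)M_P(\Q)\bs G(\A)$. The index $0$ refers to the minimal parabolic subgroup.

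For $\varphi\in\AF_P$ and $\lambda\in\aaa_{P,\C}^*$ we have the meromorphically continued Eisenstein series
\[
E(g,\varphi,\lambda)=\sum_{\gamma\in P(\Q)\bs G(\Q)}\varphi(\gamma g)e^{\sprod\lambda{H_P(\gamma g)}}
\]
and the intertwining operators $M(w,\lambda):\AF_P\to\AF_{P'}$, $w\in W(P,P')$. The vectors $M(w,\lambda)\varphi$ span a finite-dimensional space, on which we fix a norm. For $Q\subset P$ we write $\Phi_Q^P$ for the roots in $\Phi_Q$ that occur in $M_P$, and $E^P$ for the series taken over $Q(\Q)\bs P(\Q)$.

Let $\g$ be the Lie algebra of $G$, and let $\delta(X)$ be the right action of $X\in\mathcal U(\g_\C)$. Fix a height $\norm\cdot$ on $G(\A)$, scaled so that $\norm g\ge2$. The letters $A$ and $C$ denote positive constants which may change from one occurrence to the next. Finally, put
\[
d=\max\{\dim U_P: P\in\stds\text{ is a maximal proper parabolic subgroup}\}.
\]

\subsection{Exceptional sets}
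\begin{definition}
\begin{enumerate}
\item A set $\Omega\subset\C$ is \emph{$\eta$-thin} if its intersection with any disc of radius $1$ can be covered by countably many discs whose radii have sum at most $\eta$.
\item A multiset $Z\subset\C$ is \emph{$\kappa$-admissible} if it lies in a vertical strip, and there is a nonempty finite set $\Sigma\subset\R$ such that for $t\in\R$
\[
\sum_{z\in Z,\ \abs{\Im z-t}\le1}1\ll(2+\abs t)^\kappa,\qquad
\sum_{z\in Z,\ \abs{\Im z-t}\le1}\dist(\Re z,\Sigma)\ll\log(2+\abs t).
\]
\end{enumerate}
\end{definition}

Both notions are preserved by finite unions and by the maps $s\mapsto cs+b$ with $c>0$ and $b\in\C$, except that $\eta$ is multiplied by a constant.

\subsection{The main result}\label{thm: main}
\begin{theorem}
There exists $\vartheta\in(0,1)$, depending only on $G$, such that the following holds with $\kappa=d-\vartheta$. Let $P\in\stds$, $\varphi\in\AF_P$ and $w\in W(P,P')$.
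\begin{enumerate}
\item There are entire functions $q_\alpha\not\equiv0$, $\alpha\in\Phi_P$, whose multisets of zeros are $\kappa$-admissible, such that for
\[
q(\lambda)=\prod_{\alpha\in\Phi_P}q_\alpha(\sprod\lambda{\alpha^\vee})
\]
the functions $q(\lambda)E(\varphi,\lambda)$ and $q(\lambda)M(w,\lambda)\varphi$ are entire.
\item For every $\eta>0$ there are an $\eta$-thin set $\Omega$ and a constant $A$ such that
\begin{align*}
\abs{\delta(X)E(g,\varphi,\lambda)}&\ll_X(2+\abs\lambda)^{A+\deg X}\norm g^{A(1+\abs{\Re\lambda})},\\
\norm{M(w,\lambda)\varphi}&\ll(2+\abs\lambda)^Ae^{A\abs{\Re\lambda}}
\end{align*}
for all $X\in\mathcal U(\g_\C)$, $g\in G(\A)$, and $\lambda\in\aaa_{P,\C}^*$ such that $\sprod\lambda{\alpha^\vee}\notin\Omega$ for every $\alpha\in\Phi_P$.
\item The $q_\alpha$ can be chosen so that for all $X$, $g$ and $\lambda$
\begin{align*}
\abs{q(\lambda)}+\norm{q(\lambda)M(w,\lambda)\varphi}&\ll\exp(C\abs\lambda^{d+1-\vartheta}),\\
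\abs{q(\lambda)\delta(X)E(g,\varphi,\lambda)}&\ll_X\exp(C\abs\lambda^{d+1-\vartheta})\norm g^{A(1+\abs{\Re\lambda})}.
\end{align*}
In particular, $E(\varphi,\lambda)$ and $M(w,\lambda)\varphi$ have order less than $d+1$.
\end{enumerate}
\end{theorem}

All constants other than $\vartheta$ may depend on $\varphi$.

\subsection{Truncation}\label{sec: trunc}
Fix a right $\K$-invariant Siegel set $\Sieg\subset G(\A)^1$ with $G(\Q)\Sieg=G(\A)^1$. Let $\Lambda^Y$ be Arthur's truncation operator, for $Y\in\aaa_0^G$ sufficiently regular. We use the following facts from \cite[\S1 and Lemma 4.2]{A1}.

The value $\Lambda^Y\phi(x)$ is a finite signed sum of values of constant terms of $\phi$. It equals $\phi(x)$ if $\sprod\varpi{H_0(\gamma x)-Y}<0$ for all $\gamma\in G(\Q)$ and all fundamental weights $\varpi$. The operator $\Lambda^Y$ commutes with $\K$ and is an orthogonal projection of $L^2(G(\Q)\bs G(\A)^1)$. Given $Y$, $A$, $A'$ and an open compact subgroup $K_f$ of $G(\A_f)$, there are finitely many $X_i\in\mathcal U(\g_\C)$ such that
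\begin{equation}\label{eq: rapid}
\sup_{x\in\Sieg}\norm x^{A'}\abs{\Lambda^Y\phi(x)}\le\sum_i\sup_{x\in\Sieg}\norm x^{-A}\abs{\delta(X_i)\phi(x)}
\end{equation}
for all smooth right $K_f$-invariant $\phi$.

Let $Q\in\stds$ and let $\pi$ be an irreducible cuspidal representation of $M_Q(\A)$ which is trivial on $A_Q$. We always fix a sufficiently small factorizable open subgroup $K_f$ of $\prod_p\K_p$. Let $\AF_{Q,\pi}\subset\AF_Q$ be the pre-Hilbert space of $K_f$-fixed, $\K_\infty$-finite vectors in the representation unitarily induced from the $\pi$-isotypic cusp forms. For $\psi\in\AF_{Q,\pi}$, Langlands's inner product formula reads
\begin{multline}\label{eq: MS}
(\Lambda^YE(\psi,\mu),\Lambda^YE(\psi,\bar\nu))\\=\sum_{Q'\in\stds}\ \sum_{w,w'\in W(Q,Q')}
\frac{e^{\sprod{w\mu+w'\nu}Y}}{\theta_{Q'}(w\mu+w'\nu)}\,(M(w,\mu)\psi,M(w',\bar\nu)\psi),
\end{multline}
where $\theta_{Q'}$ is a positive multiple of $\prod_{\alpha\in\Delta_{Q'}}\sprod\cdot{\alpha^\vee}$.

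\section{An example: \texorpdfstring{$\SL_2$}{SL2}}\label{sec: SL2}

This section is motivation only. For $\SL_2(\Z)$ the intertwining operator is the scalar $M(s)=\xi(s)/\xi(s+1)$, where $\xi$ is the completed zeta function. Its zeros $z$ in the right half-plane are those of $\xi$, and its poles in the left half-plane are the points $-\bar z$.

The Euler product and the Maass--Selberg relation suffice to show that the sum of $\Re z$ over the zeros with $\abs{\Im z-T}\le1$ is $O(\log T)$. The symmetry $z\mapsto1-\bar z$ converts this into a bound for the number of these zeros. However, the symmetry does not come from the relation $M(s)M(-s)=1$, and its analogue is unknown for general groups. We must therefore allow for a large number of zeros very close to the imaginary axis.

Such zeros have little influence on the size of $M(s)$. Indeed, the factor $(s-z)/(s+\bar z)$ is close to $1$ unless $s$ is within $O(\Re z)$ of $z$. This is behind the second part of Theorem \ref{thm: main}.

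To count them, note that each zero near $\iii T$ contributes at least a fixed amount to the continuous spectrum of the truncated space. The principal series with parameter $\iii T$ has a vector which is nearly an eigenvector for all elements of a box of sides $1\times1\times T^{-1}$ in $\SL_2(\R)$. About $T$ such boxes cover the bulk of $\SL_2(\Z)\bs\SL_2(\R)$, and so there are $O(T)$ zeros near $\iii T$. In general the box has $\dim U_P$ short sides. This much uses no arithmetic. The saving $\vartheta$ comes from the Hecke operators.

\section{Rank one operators}\label{sec: rankone}

\subsection{Setup}\label{sec: setup}
Let $Q$ and $\pi$ be as in \S\ref{sec: trunc}, and let $\alpha\in\Delta_Q$. Let $Q_\alpha\supset Q$ be the parabolic subgroup with $\Phi_Q^{Q_\alpha}=\{\alpha\}$, and put
\[
U_\alpha=U_Q\cap M_{Q_\alpha},\qquad d_\alpha=\dim U_\alpha.
\]
Since $U_\alpha$ lies in the unipotent radical of a maximal parabolic subgroup, $d_\alpha\le d$. If $w\in W(Q,Q')$ is the elementary symmetry attached to $\alpha$, then $M(w,\mu)$ depends only on $s=\sprod\mu{\alpha^\vee}$. We denote it by
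\[
M(s):\AF_{Q,\pi}\to\AF_{Q',w\pi}.
\]
It satisfies
\begin{equation}\label{eq: FE}
M(s)^{-1}=M(-\bar s)^*,
\end{equation}
and so it is holomorphic and unitary on $\iii\R$.

Let $V\ne0$ be the finite-dimensional subspace of $\AF_{Q,\pi}$ cut out by a finite set of $\K_\infty$-types. The following facts are classical \cite[II.1.6 and IV.3]{MW}. In the half-plane $\Re s\ge0$, the restriction of $M(s)$ to $V$ has finitely many poles, all real. It is bounded on each set $\{0\le\Re s\le\sigma,\ \abs{\Im s}\ge1\}$, by the positivity of \eqref{eq: MS} for $M_{Q_\alpha}$. For $\Re s$ large it is $O(e^{c\Re s})$ for some $c\ge0$, by absolute convergence.

\subsection{Normalization}\label{sec: norm}
Call a nonzero meromorphic function of $s$ \emph{elementary} if it is a finite product of rational functions of $s$, rational functions of $p^{-cs}$, exponentials $e^{as}$, and quotients $\Gamma(cs+b)/\Gamma(cs+b+a)$. Here $p$ is prime, $c>0$, $a\in\R$ and $b\in\C$. An elementary function $f$ satisfies
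\begin{equation}\label{eq: elem}
\abs{f(s)}^{\pm1}\ll\abs s^Ae^{A\Re s}\quad(\Re s\text{ large}),\qquad
\Re\frac{f'}f(\iii t)=O(1)\quad(\abs t\text{ large}),
\end{equation}
the latter wherever $f'/f$ is finite. This follows from Stirling's formula and the fact that $\Re\frac u{u-u_0}$ is bounded on the circle $\abs u=1$ for any fixed $u_0\in\C$.

By Arthur's normalization of the local intertwining operators \cite[Theorem 2.1 and \S3]{A2} we can write
\[
M(s)=n(s)\,j\circ R(s),\qquad R(s)=R_\infty(s)\otimes\bigotimes_{p\in S}R_p(s).
\]
Here $j$ is a fixed unitary isomorphism, $S$ is a large finite set of primes, and the operators $R_v(s)$ are unitary on $\iii\R$. The $\K_\infty$-finite matrix coefficients of $R_\infty(s)$ are rational in $s$. Each $R_p(s)$ acts on a finite-dimensional space and is rational in $p^{-cs}$ for some $c>0$.

The scalar $n(s)$ is the product of an elementary function and the partial Euler product $n^S(s)$ given by the Gindikin--Karpelevich formula \cite{La2}. The latter tends to $1$ uniformly as $\Re s\to\infty$. The archimedean factor $r_\infty(s)$ of $n(s)$ is a ratio of archimedean $L$-factors of degree $d_\alpha$. Up to a constant it is a product of quotients of Gamma functions as above, and $\abs{r_\infty(s)}\asymp\abs s^{-d_\alpha/2}$ for $\Re s$ large.

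Since $\abs{n(\iii t)}=1$, the function
\[
\omega(t)=-\frac{n'}n(\iii t),\qquad t\in\R,
\]
is real and continuous.

\begin{lemma}
There is a constant $C$ such that $\Re(R'(\iii t)\psi,R(\iii t)\psi)\le C\norm\psi^2$ for all $t\in\R$ and all $\psi\in\AF_{Q,\pi}$, whatever their $\K_\infty$-types.
\end{lemma}

\begin{proof}
Each $R_p'(\iii t)$ is continuous and periodic, hence bounded. So we need only consider $R_\infty=r_\infty^{-1}J$, where $J$ is the unnormalized operator.

By the subrepresentation theorem, $J(s)$ is the restriction of an intertwining operator between principal series. The latter is a composition of operators of real rank one, at arguments $cs+b$ with $c>0$. Each of these has at most simple poles, lying in an arithmetic progression which tends to $-\infty$ and is independent of the $\K_\infty$-type \cite{KS}. Also, $r_\infty^{-1}$ has finitely many poles with $\Re s>0$. Hence there is a single finite product $b_\infty(s)$ of factors $(s-z)/(s+\bar z)$, $\Re z>0$, such that $b_\infty R_\infty$ is holomorphic for $\Re s\ge0$ on every $\K_\infty$-type.

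On each $\K_\infty$-type, $b_\infty R_\infty$ is rational and is unitary on $\iii\R$. It is therefore bounded at infinity, and by the maximum principle it is a contraction for $\Re s\ge0$. Thus the derivative of $\norm{(b_\infty R_\infty)(\sigma+\iii t)\psi}^2$ at $\sigma=0$ is nonpositive. As $b_\infty'/b_\infty$ is bounded on $\iii\R$, the lemma follows.
\end{proof}

\subsection{The determinant}\label{lem: det}
Let $b(s)$ be the product of $(s-\sigma)/(s+\sigma)$ over the poles $\sigma>0$ of $M(s)|_V$, taken with multiplicity. By \S\ref{sec: setup}, for suitable $c\ge0$ the function
\[
\tilde M(s)=b(s)e^{-cs}M(s)|_V
\]
is holomorphic and bounded for $\Re s\ge0$. Let $D(s)$ be its determinant with respect to fixed orthonormal bases, and let $\ZZ$ be the multiset of zeros of $D$ with $\Re s>0$.

\begin{lemma}
There are $a\ge0$ and $\sigma_1>1$ such that $\ZZ$ lies in the strip $0<\Re s\le\sigma_1-1$, and
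\begin{gather}
\label{eq: Bl}-\log\abs{D(s)}=a\Re s+\frac12\sum_{z\in\ZZ}\log\Big(1+\frac{4\Re z\Re s}{\abs{s-z}^2}\Big)\qquad(\Re s\ge0),\\
\label{eq: far}-\log\abs{D(s)}\ll\log(2+\abs s)+\Re s\qquad(\Re s\ge\sigma_1),\\
\label{eq: weighted}\sum_{z\in\ZZ}\frac{\Re z}{1+(t-\Im z)^2}\ll\log(2+\abs t)\qquad(t\in\R),\\
\label{eq: phase}\sum_{z\in\ZZ}\frac{2\Re z}{\abs{\iii t-z}^2}=\dim V\cdot\omega(t)+O(1)\qquad(t\in\R).
\end{gather}
\end{lemma}

\begin{proof}
The function $D$ is bounded and holomorphic on the closed half-plane, and has modulus one on its boundary. Hence it is $e^{-as}$ times a Blaschke product, which is \eqref{eq: Bl}. On the other hand, $D$ is an elementary function times $(n^S)^{\dim V}$. By \eqref{eq: elem} this gives the location of $\ZZ$, as well as \eqref{eq: far}.

Comparing \eqref{eq: Bl} and \eqref{eq: far} at $s=\sigma_1+\iii t$ gives \eqref{eq: weighted}. Finally, differentiate \eqref{eq: Bl} with respect to $\Re s$ at $s=\iii t$, and apply \eqref{eq: elem} to $D/n^{\dim V}$. This gives \eqref{eq: phase}.
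\end{proof}

\begin{remark}
More precisely, $-\log\abs{D(\sigma_1+\iii t)}=\frac12d_\alpha\dim V\log(2+\abs t)+O(1)$. Integrate this over $[-T,T]$. The contribution of $z$ to \eqref{eq: Bl} has integral $2\pi\Re z$ over the whole line, and \eqref{eq: weighted} bounds the effect of the endpoints by $O(\log^2T)$. We get the analogue of a formula of Selberg \cite{Se}:
\[
\sum_{z\in\ZZ,\ \abs{\Im z}\le T}\Re z=\frac{d_\alpha\dim V}{2\pi}\,T\log T+O(T).
\]
By \eqref{eq: FE}, $M(s)|_V$ always has $\gg T\log T$ poles of height at most $T$. So its order is never less than one.
\end{remark}

\section{Counting the poles}\label{sec: count}

\subsection{Statement}\label{prop: count}
\begin{proposition}
There is $\vartheta\in(0,1)$, depending only on $G$, such that for any $Q$, $\alpha$ and $\pi$ as above
\[
\int_{t_0}^{t_0+1}\abs{\omega(t)}\,dt\ll_\pi(2+\abs{t_0})^{d_\alpha-\vartheta},\qquad t_0\in\R.
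\]
\end{proposition}

The proof occupies the rest of this section. By \eqref{eq: phase}, $\omega$ is bounded below. It is therefore enough to treat the positive part $(\omega-C)_+$ for some constant $C$, and we may assume that $T=\abs{t_0}$ is large.

We first reduce to a simple group. Let $G'$ be the simply connected cover of the $\Q$-simple normal subgroup of $M_{Q_\alpha}$ that contains $U_\alpha$. The inverse image of $Q$ is a maximal parabolic subgroup $M'\ltimes U_\alpha$ of $G'$. Choose a cusp form in $\pi$ that does not vanish at the identity. Its pullback to $M'(\A)$ is a nonzero cusp form. At almost all primes it is a Hecke eigenfunction, whose Satake parameter is the image of that of $\pi$. Let $\pi'$ be an irreducible constituent of the representation it generates.

The Gindikin--Karpelevich factor of $\pi_p$ depends only on this image. Hence, for $S$ large, $\pi$ and $\pi'$ have the same function $n^S$, and by \eqref{eq: elem} their functions $\omega$ differ by $O(1)$. Only finitely many groups $G'$ arise from $G$.

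So for the rest of the section we assume that $G$ is $\Q$-simple and simply connected, and that $Q=M\ltimes U$ is maximal, with $\dim U=d_\alpha$. Define $\varpi\in\aaa_Q^*$ by $\sprod\varpi{\alpha^\vee}=1$. Let $I(\cdot,t)$ be the unitary representation of $G(\A)$ induced from the $\pi$-isotypic cusp forms twisted by $\iii t\varpi$. Fix $Y$ and write $\Lambda=\Lambda^Y$.

\subsection{A spectral inequality}\label{lem: spec}
For a bi-$K_f$-invariant function $h\in C_c^\infty(G(\A))$ put
\[
K_h(x,y)=\sum_{\gamma\in G(\Q)}h(x^{-1}\gamma y).
\]

\begin{lemma}
There is a constant $C$ such that, uniformly in $h$,
\[
\int_{\abs t\ge1}(\omega(t)-C)_+\norm{I(h,t)}^2\,dt\ll\int_\X\norm{\Lambda K_h(\cdot,y)}_2^2\,dy,
\]
where the norm on the left is the operator norm.
\end{lemma}

\begin{proof}
In \eqref{eq: MS} take $\mu=\bar\nu=(\sigma+\iii t)\varpi$ with $\abs t\ge1$, and let $\sigma\to0$. The terms with $w\ne w'$ are $O(\norm\psi^2)$ by unitarity. Combining the other two terms, we get for some $c>0$
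\[
\norm{\Lambda E(\psi,\iii t\varpi)}_2^2=-c\Re(M'(\iii t)\psi,M(\iii t)\psi)+O(\norm\psi^2),
\]
uniformly in $\psi\in\AF_{Q,\pi}$. By Lemma \ref{sec: norm},
\begin{equation}\label{eq: lower}
(\omega(t)-C)_+\norm\psi^2\ll\norm{\Lambda E(\psi,\iii t\varpi)}_2^2.
\end{equation}

Suppose first that $h$ is left $\K_\infty$-finite, so that $I(h,t)$ preserves $\AF_{Q,\pi}$. Let $\Lambda$ act on the first variable of $K_h$. For fixed $x$ the function $\Lambda K_h(x,\cdot)$ has compact support, and
\[
\int_\X\Lambda K_h(x,y)E(y,\psi,\iii t\varpi)\,dy=\Lambda E(x,I(h,t)\psi,\iii t\varpi).
\]
On each of the half-lines $\pm t>0$, the formation of wave packets of Eisenstein series is a multiple of an isometry into $L^2(\X)$ \cite[VI.2.1]{MW}. Let $\psi$ run over an orthonormal basis of $\AF_{Q,\pi}$. Bessel's inequality gives
\[
\int_\R\sum_\psi\abs{\Lambda E(x,I(h,t)\psi,\iii t\varpi)}^2\,dt\ll\int_\X\abs{\Lambda K_h(x,y)}^2\,dy.
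\]
Integrating over $x$ and using \eqref{eq: lower}, we obtain the lemma, even with the Hilbert--Schmidt norm on the left.

For general $h$, apply this to $e*h$, where $e$ is the idempotent attached to a finite set of $\K_\infty$-types. The right-hand side for $e*h$ is at most that for $h$, since $\delta(e)$ is an orthogonal projection commuting with $\Lambda$. Now let the set of $\K_\infty$-types increase.
\end{proof}

\subsection{The archimedean test function}\label{lem: arch}
Let $\bar Q=M\ltimes\bar U$ be the opposite parabolic subgroup, so that $\g=\bar{\mathfrak q}\oplus\uuu$. Write $\Xi_\uuu$ for the $\uuu$-component of $\Xi\in\g_\R$. Fix an $\Ad(\K_\infty)$-invariant Euclidean norm on $\g_\R$. Fix also $\epsilon_0>0$ so small that $\exp$ is a diffeomorphism on a neighborhood of the ball $\abs\Xi\le\epsilon_0$. Let $I_\infty(\cdot,t)$ be the representation of $G(\R)$ induced from $\pi_\infty$ twisted by $\iii t\varpi$.

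\begin{lemma}
There is $h_\infty\in C_c^\infty(G(\R))$, depending on $t_0$ and supported in a fixed compact set, with the following properties.
\begin{enumerate}
\item $\norm{I_\infty(h_\infty,t)}\ge\frac12$ for $\abs{t-t_0}\le1$.
\item $\norm{h_\infty}_2^2\ll T^{d_\alpha}$, and the derivatives of $h_\infty$ of order $l$ are $O_l(T^{d_\alpha+l})$.
\item Every element of $(\supp h_\infty)(\supp h_\infty)^{-1}$ has the form $\exp\Xi$ with $\abs\Xi\le\epsilon_0$ and $\abs{\Xi_\uuu}\ll T^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Realize $I_\infty(\cdot,t)$ on $L^2(\bar U(\R),\pi_\infty)$ by restriction of functions. In this model
\[
I_\infty(x,t)=e^{\iii t\ell(x)}I_\infty(x,0),\qquad x\in\bar Q(\R),
\]
where $\ell(m\bar u)=\sprod\varpi{H_Q(m)}$. Fix a unit vector $f$ which is the product of a function in $C_c^\infty(\bar U(\R))$ and a smooth vector of $\pi_\infty$. An element $X\in\uuu_\R$ acts by a first order operator whose coefficients are smooth on $\bar U(\R)$ and affine in $t$. Hence
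\[
\norm{I_\infty(\exp X,t)f-f}\le\norm{dI_\infty(X,t)f}\ll(1+\abs t)\abs X.
\]

Take smooth probability densities $\chi_1$ on $\bar Q(\R)$ and $\chi_2$ on $\uuu_\R$, supported near the identity and near $0$. Define $h_\infty$ by
\[
\int h_\infty(g)F(g)\,dg=\iint\chi_1(x)\chi_2(X)e^{-\iii t_0\ell(x)}F(x\exp(X/T))\,dX\,dx
\]
for all continuous $F$. If the supports of $\chi_1$ and $\chi_2$ are small enough, independently of $t_0$, then $\norm{I_\infty(h_\infty,t)f-f}\le\frac12$ for $\abs{t-t_0}\le1$. This proves (1).

The map $(x,X)\mapsto x\exp X$ is a diffeomorphism onto an open set, and $\norm{h_\infty}_1=1$. This gives (2). The elements in (3) are close to the identity and lie within $O(T^{-1})$ of a small neighborhood of the identity in $\bar Q(\R)$, whence (3).
\end{proof}

\subsection{The amplifier}\label{lem: amp}
Fix a lattice $\g_\Z\subset\g$ with a basis of weight vectors for the maximal split torus. Let $L$ be large, and let $\mathcal L$ be the set of primes in $[L,2L]$ that split completely in a fixed splitting field of $G$. By Chebotarev's theorem,
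\[
N:=\#\mathcal L\asymp L/\log L.
\]
For $p\in\mathcal L$ the group $G$ is split over $\Q_p$, and $\K_p\subset K_f$ is hyperspecial. We normalize $\vol\K_p=1$, and regard a bi-$\K_p$-invariant function on $G(\Q_p)$ as an element of the Hecke algebra of $K_f$.

\begin{lemma}
The interval $[t_0,t_0+1]$ is the union of $O(\log L)$ intervals $J$, for each of which there is a bi-$K_f$-invariant function $h_f$ on $G(\A_f)$ with the following properties.
\begin{enumerate}
\item For $t\in J$, $h_f$ acts on the $K_f$-fixed vectors of $I(\cdot,t)$ by a scalar $\ge N/4$.
\item $\norm{h_f}_2^2\ll N$.
\item $\supp h_f\subset\bigcup_{p\in\mathcal L}C_pK_f$. Here $C_p=C_p^{-1}\subset G(\Q_p)$ is a bi-$\K_p$-invariant set of volume $O(p^A)$, on which the matrix entries of $\Ad$ lie in $p^{-A}\Z_p$, and the integer $A$ depends only on $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a dominant coroot $\zeta$ of the absolute root system, and let $\rho$ be half the sum of the positive roots. Let $\tau_p$ be $p^{-\sprod\rho\zeta}$ times the characteristic function of $\K_p\zeta(p)\K_p$. It is self-adjoint, and $1\le\norm{\tau_p}_2\ll1$. By Macdonald's formula \cite{Ma}, its Satake transform is bounded on the tempered spectrum, uniformly in $p$. The Plancherel formula gives $\norm{\tau_p*\tau_p}_2\ll1$. Thus
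\[
\tau_p'=\norm{\tau_p}_2^2\mathbf 1_{\K_p}-\tau_p*\tau_p
\]
vanishes on $\K_p$ and satisfies $\norm{\tau_p'}_2\ll1$. Let $C_p$ be the union of the supports of $\tau_p$ and $\tau_p*\tau_p$. It has the properties stated in (3).

Let $\lambda_p(t)\in\R$ be the eigenvalue of $\tau_p$ in $I(\cdot,t)$. Suppose that $\lambda_p(t)\ge\frac12$, or $\lambda_p(t)\le-\frac12$, or $\abs{\lambda_p(t)}\le\frac12$. Then $\tau_p$, or $-\tau_p$, or $\tau_p'$, respectively, has eigenvalue at least $\frac12$.

The function $\lambda_p$ is a Laurent polynomial of bounded degree in $p^{\iii ct}$, for a fixed $c$. Unless it is constant, it takes the values $\pm\frac12$ at $O(\log L)$ points of $[t_0,t_0+1]$. Call these the break points of $p$. Altogether there are $O(N\log L)$ break points, counted with multiplicity. We may therefore cut $[t_0,t_0+1]$ into $O(\log L)$ intervals $J$, each having at most $N/2$ break points in its interior.

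Given $J$, at least $N/2$ primes of $\mathcal L$ have no break point in its interior. For each of them, one of $\tau_p$, $-\tau_p$, $\tau_p'$ has eigenvalue at least $\frac12$ throughout $J$. Let $h_f$ be the sum of these functions. They have disjoint supports in $G(\A_f)$, so (2) holds.
\end{proof}

\subsection{The geometric estimate}\label{lem: geom}
\begin{lemma}
There is $c_0>0$, depending only on $G$, such that for $L=T^{c_0}$ and $h=h_\infty\otimes h_f$ as above,
\[
\int_\X\norm{\Lambda K_h(\cdot,y)}_2^2\,dy\ll NT^{d_\alpha}.
\]
\end{lemma}

\begin{proof}
We assume that $L\le T$. All exponents of $L$ below depend only on $G$.

Put $\md(x)=e^{\sprod{2\rho_0}{H_0(x)}}$. On $\Sieg$, each of $\md(x)$ and $\norm x$ is bounded by a constant times a power of the other. We use three facts of reduction theory. First, every $x\in\Sieg$ has the form $ax'$, where $x'$ lies in a fixed compact set, and $a\in A_0$ satisfies $a^\beta\gg1$ for all positive roots $\beta$. Second, by the Iwasawa form of the Haar measure,
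\begin{equation}\label{eq: logvol}
\int_{\Sieg_B}\md(x)\,dx\ll(\log B)^{\dim\aaa_0},\qquad\Sieg_B=\{x\in\Sieg:\md(x)\le B\},\quad B\ge2.
\end{equation}
Third \cite[I.2.4]{MW}, for any compact set $\mathcal C\subset G(\A)$,
\begin{equation}\label{eq: lattice}
\#\{\gamma\in G(\Q):x^{-1}\gamma y\in\mathcal C\}\ll_{\mathcal C}\md(x),\qquad x\in\Sieg,\ y\in G(\A).
\end{equation}
Since $y$ is arbitrary, the constant is the same for all right translates of $\mathcal C$. The supports of $h$ and $h*h^*$ are covered by $O(L^A)$ right translates of a fixed compact set.

\emph{Step 1: removing the truncation.}
Let $\phi=K_h(\cdot,y)$. By \eqref{eq: lattice} and Lemma \ref{lem: arch},
\[
\abs{\delta(X)\phi(x)}\ll_XT^{A+\deg X}\md(x)
\]
on $\Sieg$, uniformly in $y$. By \eqref{eq: rapid}, $\abs{\Lambda\phi(x)}\ll T^A\md(x)^{-2}$. Take for $B$ a sufficiently large fixed power of $T$, and let $\X_B$ be the image of $\Sieg_B$ in $\X$. Then the integral of $\abs{\phi\Lambda\phi}$ over $\X\setminus\X_B$ is $O(1)$. Since $\Lambda$ is an orthogonal projection,
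\[
\norm{\Lambda\phi}_2^2=(\Lambda\phi,\phi)\le\norm{\Lambda\phi}_2\norm\phi_{L^2(\X_B)}+O(1),
\]
and so $\norm{\Lambda\phi}_2^2\le\norm\phi_{L^2(\X_B)}^2+O(1)$.

Now $\int_\X\abs{K_h(x,y)}^2dy=K_{h*h^*}(x,x)$, and $\abs{h*h^*}\le\norm h_2^2\ll NT^{d_\alpha}$. It remains to prove that
\begin{equation}\label{eq: goal}
\int_{\Sieg_B}\NN(x)\,dx\ll1,\qquad\NN(x)=\#\{\gamma\in G(\Q):x^{-1}\gamma x\in\supp(h*h^*)\}.
\end{equation}
We will show that for some $c>0$ and $A$, depending only on $G$,
\begin{equation}\label{eq: avg}
\int_{\K_\infty}\NN(xk)\,dk\ll1+L^AT^{-c}\md(x),\qquad x\in\Sieg,
\end{equation}
provided that $L$ is a sufficiently small power of $T$. As $\Sieg_B$ is right $\K_\infty$-invariant, \eqref{eq: goal} then follows from \eqref{eq: logvol} for small $c_0$.

Fix $x\in\Sieg$. If $\gamma$ contributes to $\NN(xk)$ for some $k\in\K_\infty$, then
\begin{equation}\label{eq: gam}
x_\infty^{-1}\gamma x_\infty=\exp\Xi,\quad\abs\Xi\le\epsilon_0,\qquad x_f^{-1}\gamma x_f\in C_pC_{p'}K_f
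\end{equation}
for some $p,p'\in\mathcal L$. Moreover, it contributes only for those $k$ with $\abs{(\Ad(k^{-1})\Xi)_\uuu}\ll T^{-1}$. By \eqref{eq: lattice}, there are $O(L^A\md(x))$ elements $\gamma$ satisfying \eqref{eq: gam}. If $\Xi=0$ then $\gamma=1$, which accounts for the first term in \eqref{eq: avg}.

\emph{Step 2: the elements with $\abs\Xi\ge T^{-1/2}$.}
For $\Xi\ne0$, the real analytic function $k\mapsto(\Ad(k^{-1})\Xi)_\uuu$ does not vanish identically on $\K_\infty$. Otherwise, since $G(\R)=\K_\infty\bar Q(\R)$, the element $\Xi$ would lie in the largest ideal of $\g_\R$ contained in $\bar{\mathfrak q}_\R$. This ideal is proper and defined over $\Q$, so it is zero.

The group $\K_\infty$ is connected, because $G$ is simply connected. By compactness, the order of vanishing of our function is bounded uniformly in $k$ and in $\Xi$ on the unit sphere. Thus, locally in $(k,\Xi)$, some directional derivative of bounded order of one of its coordinates is bounded away from zero. The one-variable sublevel set estimate and Fubini's theorem give $c_1>0$, depending only on $G$, such that
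\[
\vol\{k\in\K_\infty:\abs{(\Ad(k^{-1})\Xi)_\uuu}\le\epsilon\abs\Xi\}\ll\epsilon^{c_1},\qquad\Xi\ne0,\ \epsilon>0.
\]
So the elements with $\abs\Xi\ge T^{-1/2}$ contribute $O(L^AT^{-c_1/2}\md(x))$ to \eqref{eq: avg}.

\emph{Step 3: the elements with $0<\abs\Xi<T^{-1/2}$.}
Fix $p$ and $p'$. By \eqref{eq: gam}, the characteristic polynomial of $\Ad(\gamma)$ has rational coefficients with denominator $O(L^A)$. They differ by $O(T^{-1/2})$ from the coefficients of $(u-1)^{\dim G}$. If $c_0$ is small and $T$ is large, the two polynomials are equal.

Hence $\Ad(\gamma)$ is unipotent, and $\log\Ad(\gamma)=\ad X$ for some $X\in\g(\Q)$. We have $\Ad(x_\infty^{-1})X=\Xi$, so $X$ is nonzero and determines $\gamma$. The logarithm of a unipotent matrix is given by a fixed polynomial, and $x_f$ lies in a fixed compact set. Writing $x=ax'$ as above, we therefore have
\[
X\in m^{-1}\g_\Z,\qquad\abs{\Ad(a^{-1})X}\ll T^{-1/2},
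\]
for an integer $m=O(L^A)$ that does not depend on $\gamma$.

Let $\beta_1,\dots,\beta_{\dim G}$ be the weights of the basis of $\g_\Z$. We may assume that $mT^{-1/2}\le1$. The number of possible $X\ne0$ is at most
\[
\prod_i\big(1+CmT^{-1/2}a^{\beta_i}\big)-1\ll mT^{-1/2}\prod_i\max(1,a^{\beta_i})\ll mT^{-1/2}\md(x).
\]
Summing over $p$ and $p'$, these elements contribute $O(L^AT^{-1/2}\md(x))$. This proves \eqref{eq: avg}.
\end{proof}

\subsection{Proof of Proposition \ref{prop: count}}
Take $L=T^{c_0}$, and let $J$ and $h$ be as above. By Lemmas \ref{lem: arch} and \ref{lem: amp}, $\norm{I(h,t)}\ge N/8$ for $t\in J$. Lemmas \ref{lem: spec} and \ref{lem: geom} give
\[
N^2\int_J(\omega(t)-C)_+\,dt\ll NT^{d_\alpha}.
\]
Summing over $J$, we get
\[
\int_{t_0}^{t_0+1}(\omega(t)-C)_+\,dt\ll T^{d_\alpha-c_0}\log^2T.
\]
Any $\vartheta<\min(c_0,1)$ will do. \qed

\section{The size of the rank one operators}\label{sec: size}

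\subsection{}\label{prop: size}
We return to a general group $G$ and to the notation of \S\ref{sec: rankone}. Let $\kappa=d-\vartheta$.

\begin{proposition}
\begin{enumerate}
\item The poles of $M(s)|_V$, counted with their orders, form a $\kappa$-admissible multiset.
\item For every $\eta>0$ there are an $\eta$-thin set $\Omega$ and a constant $A$ with the following property. If $s\notin\Omega$, then $M(s')|_V$ is holomorphic for $\abs{s'-s}\le(2+\abs s)^{-A}$, and on this disc
\[
\norm{M(s')|_V}\ll(2+\abs s)^Ae^{A\abs{\Re s}}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Recall that $\tilde M$ is bounded for $\Re s\ge0$. By \eqref{eq: FE} and Cramer's rule,
\begin{equation}\label{eq: two}
\norm{M(s)|_V}\ll\abs{b(s)}^{-1}e^{c\Re s},\qquad\norm{M(-\bar s)|_V}\ll\abs{D(s)}^{-1}\qquad(\Re s\ge0).
\end{equation}
So, apart from the finitely many zeros of $b$, the poles are contained with multiplicity in $\{-\bar z:z\in\ZZ\}$.

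Each $z\in\ZZ$ with $\abs{\Im z-t_0}\le1$ contributes at least $4\arctan(1/\sigma_1)$ to the integral of the left-hand side of \eqref{eq: phase} over $[t_0-2,t_0+2]$. By Proposition \ref{prop: count}, the number of such $z$ is $O((2+\abs{t_0})^\kappa)$. Together with \eqref{eq: weighted}, this proves (1), with $\Sigma=\{0\}$.

For (2), let $\mathfrak m$ be the measure that puts mass $\Re z$ at each $z\in\ZZ$. Let $\mathcal D(s,r)$ be the closed disc of center $s$ and radius $r$. For a large constant $B$, let $\Omega_1$ be the set of $s\in\C$ such that
\[
\mathfrak m(\mathcal D(s,r))>Br\log(2+\abs s)\quad\text{for some }r\in(0,2].
\]
By \eqref{eq: weighted}, $\mathfrak m(\mathcal D(s_0,3))\ll\log(2+\abs{s_0})$ for every $s_0$. Vitali's covering lemma then shows that $\Omega_1$ is $O(1/B)$-thin.

Put $r_0(s)=(2+\abs s)^{-A_1}$. Let $\Omega_2$ be the set of $s$ within distance $2r_0(s)$ of $\ZZ$ or of a zero of $b$. By the count just proved, $\Omega_2$ is as thin as we wish if $A_1$ is large. Let $\Omega$ be the union of $\Omega_1\cup\Omega_2$ and its reflection in the imaginary axis. For suitable $B$ and $A_1$ it is $\eta$-thin.

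Let $s\notin\Omega$ and $\abs{s'-s}\le r_0(s)$, with $\sigma=\Re s'>0$. Then $\abs{b(s')}^{-1}\ll(2+\abs s)^A$. By \eqref{eq: two} and the symmetry of $\Omega$, it suffices to show that
\[
-\log\abs{D(s')}\ll\log(2+\abs s)+\sigma.
\]
By \eqref{eq: far} we may assume that $\sigma\le\sigma_1$. In \eqref{eq: Bl}, the zeros with $\abs{s'-z}>1$ contribute $O(\log(2+\abs s))$, by \eqref{eq: weighted}.

For the other zeros, put $r=\abs{s'-z}$. We claim that
\[
\log\Big(1+\frac{4\sigma\Re z}{r^2}\Big)\ll\Re z\cdot u_\sigma(r),\qquad u_\sigma(r)=\frac1\sigma\log\Big(1+\frac{\sigma^2}{r^2}\Big),
\]
with an absolute constant. If $r\ge\sigma/2$, the left-hand side is at most $4\sigma\Re z/r^2$, while $u_\sigma(r)\asymp\sigma/r^2$. If $r<\sigma/2$, then $\Re z\asymp\sigma$. In both cases the claim follows.

Next,
\[
\mathfrak m(\mathcal D(s',r))\le2Br\log(2+\abs s),\qquad0<r\le1.
\]
Indeed, the disc misses $\ZZ$ if $r<r_0(s)$, and otherwise it is contained in $\mathcal D(s,2r)$. The function $u_\sigma$ is decreasing, and its integral over $(0,\infty)$ is $\pi$ for every $\sigma$. Hence
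\[
\int_{\mathcal D(s',1)}u_\sigma(\abs{s'-z})\,d\mathfrak m(z)\le2\pi B\log(2+\abs s),
\]
which completes the proof.
\end{proof}

\section{Conclusion of proof}\label{sec: conclusion}

\subsection{From intertwining operators to Eisenstein series}\label{lem: EfromM}
\begin{lemma}
Fix $\psi\in\AF_{Q,\pi}$. There is a constant $A$ with the following property. Let $\mu_1\in\aaa_{Q,\C}^*$ and $0<r\le1$. Let $f$ be a scalar function such that $f(\mu)M(w,\mu)\psi$ is holomorphic and of norm at most $B$ on the ball $\abs{\mu-\mu_1}<2r$, for all $Q'\in\stds$ and $w\in W(Q,Q')$. Then $F(g,\mu)=f(\mu)E(g,\psi,\mu)$ is holomorphic on this ball, and
\[
\abs{\delta(X)F(g,\mu_1)}\ll_{\psi,X}Br^{-A}(2+\abs{\mu_1})^{A+\deg X}\norm g^{A(1+\abs{\Re\mu_1})}.
\]
\end{lemma}

\begin{proof}
The cuspidal components of $E(\psi,\mu)$ are sums of twists of the $M(w,\mu)\psi$. So $F$ is holomorphic by \cite[I.4.10]{MW}.

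Put $\Psi(\mu,\nu)=(\Lambda^YF(\cdot,\mu),\Lambda^YF(\cdot,\bar\nu))$, which is holomorphic in $(\mu,\nu)$. Let $\Theta$ be the product of all the denominators in \eqref{eq: MS}. It is a nonzero homogeneous polynomial in $(\mu,\nu)$, of degree $l$ say. Within distance $r$ of $x_1=(\mu_1,\bar\mu_1)$, formula \eqref{eq: MS} gives
\[
\abs{\Theta\Psi}\ll B^2(2+\abs{\mu_1})^le^{2\abs Y(1+\abs{\Re\mu_1})}.
\]
Fix a unit vector $v$ with $\Theta(v)\ne0$, and write $\Theta(x_1+uv)=\Theta(v)\prod_{i=1}^l(u-u_i)$. On the circle $\abs u=r$ we have $\abs{u-u_i}=\abs{r-\bar u_iu/r}$. The maximum principle for $\Psi(x_1+uv)\prod_i(r-\bar u_iu/r)$ therefore shows that
\[
r^l\abs{\Psi(x_1)}\ll\max_{\abs u=r}\abs{(\Theta\Psi)(x_1+uv)}.
\]
Thus, uniformly in $Y$,
\begin{equation}\label{eq: L2}
\norm{\Lambda^YF(\cdot,\mu_1)}_2\ll Br^{-A}(2+\abs{\mu_1})^Ae^{\abs Y(1+\abs{\Re\mu_1})}.
\end{equation}

Since $F(ag,\mu)=e^{\sprod\mu{H_G(a)}}F(g,\mu)$ for $a\in A_G$, it suffices to work on $G(\A)^1$. Let $\mathcal O$ be a fixed relatively compact, right $\K_\infty$-invariant, open neighborhood of the identity in $G(\R)\cap G(\A)^1$. For every fundamental weight $\varpi$ we have $\sprod\varpi{H_0(\gamma x)}\le C\log\norm x$, uniformly in $\gamma\in G(\Q)$. So we may choose $Y$ with $\abs Y\ll\log\norm g$ such that $\Lambda^YF=F$ on $g\mathcal OK_f$. The fibers of the map $g\mathcal OK_f\to\X$ have $O(\norm g^A)$ elements. By \eqref{eq: L2}, the function $\phi(x)=F(gx,\mu_1)$ satisfies
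\[
\norm\phi_{L^2(\mathcal O)}\ll Br^{-A}(2+\abs{\mu_1})^A\norm g^{A(1+\abs{\Re\mu_1})}.
\]

The Casimir element acts on $\phi$ by a scalar which is $O(1+\abs{\mu_1}^2)$, and the $\K_\infty$-types of $\phi$ lie in a fixed finite set. Let $\Delta$ be the usual elliptic combination of the Casimir elements of $G(\R)$ and $\K_\infty$. Then
\[
\norm{\Delta^k\phi}_{L^2(\mathcal O)}\ll_k(2+\abs{\mu_1})^{2k}\norm\phi_{L^2(\mathcal O)}.
\]
Interior elliptic regularity and Sobolev's inequality give the required bound for $\delta(X)\phi(1)$.
\end{proof}

\subsection{Reduction to cuspidal data}\label{sec: Franke}
Franke's theorem \cite[Corollary 1 on p.~236]{Fr} expresses every automorphic form through Laurent coefficients of cuspidal Eisenstein series. Apply it to $M_P$ and induce to $G$. It says that every element of $\AF_P$ is a finite sum of forms
\begin{equation}\label{eq: Fr}
\varphi=\partial\big[f_0(\mu)E^P(\psi,\mu)\big]_{\mu=\mu_0},\qquad f_0(\mu)=\prod_{\beta\in\Phi_Q^P}\sprod{\mu-\mu_0}{\beta^\vee}^m.
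\end{equation}
Here $Q\subset P$, $\psi\in\AF_{Q,\pi}$ and $\mu_0\in\aaa_{Q,\C}^*$. The operator $\partial$ is a differential operator in $\mu$ with constant coefficients, and the bracket is holomorphic at $\mu_0$.

We may take $m$ as large as we like. Indeed, let $\ell$ be a nonzero affine linear form vanishing at $\mu_0$. In coordinates that include $\ell$, each Taylor coefficient of a holomorphic function $F$ is also a Taylor coefficient of $\ell F$.

It is enough to prove the first two parts of Theorem \ref{thm: main} for $\varphi$ as in \eqref{eq: Fr}. View $w\in W(P,P')$ as an element of $W(Q,Q')$, with $Q'\subset P'$, that keeps the roots in $\Phi_Q^P$ positive. Then
\begin{align}
\label{eq: E}E(\varphi,\lambda)&=\partial\big[f_0(\mu)E(\psi,\mu+\lambda)\big]_{\mu=\mu_0},\\
\label{eq: M}M(w,\lambda)\varphi&=\partial\big[f_0(\mu)E^{P'}(M(w,\mu+\lambda)\psi,w\mu)\big]_{\mu=\mu_0}.
\end{align}
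To see this, start from the corresponding identities for $E^P(\psi,\mu)$ in place of $\varphi$. They hold in the range of absolute convergence by rearranging sums and integrals. Once denominators are cleared, $E^P(\psi,\mu)$ has moderate growth locally uniformly in $\mu$. So for $\Re\lambda$ sufficiently positive the identities extend to any given ball in $\mu$, and may be differentiated there. They then hold for generic $\lambda$ by continuation.

If $m$ is large, then $f_0(\mu)E^{P'}(\psi',w\mu)$ is holomorphic at $\mu_0$ for every $\psi'$ in the finite-dimensional span of the vectors $M(w,\cdot)\psi$. Hence \eqref{eq: M} expresses $M(w,\lambda)\varphi$ as a fixed linear function of finitely many derivatives of $M(w,\cdot)\psi$ at $\mu_0+\lambda$.

\subsection{Proof of Theorem \ref{thm: main}}
For every $Q'\in\stds$, decompose each $w'\in W(Q,Q')$ into elementary symmetries \cite[I.1.8 and IV.4.1]{MW}. On the $\K_\infty$-types of $\psi$, the operator $M(w',\mu)$ becomes a product of operators $M_i(\sprod\mu{\beta_i^\vee})$ of the kind studied in \S\ref{sec: rankone}. The roots $\beta_i\in\Phi_Q$ that occur are those made negative by $w'$. We list together the factors of all the $w'$.

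If $\beta_i\in\Phi_Q^P$, then $\sprod{\mu+\lambda}{\beta_i^\vee}$ does not depend on $\lambda\in\aaa_{P,\C}^*$. Likewise $f_0(\mu+\lambda)=f_0(\mu)$. For $m$ large, $f_0$ cancels the poles of all these factors when $\mu$ is in a fixed neighborhood of $\mu_0$. None of these factors occurs in \eqref{eq: M}.

Let $\mathcal I$ index the remaining factors. For $i\in\mathcal I$, the projection of $\beta_i^\vee$ to $\aaa_P$ is $c_i\alpha_i^\vee$ with $\alpha_i\in\Phi_P$ and $c_i>0$. Put
\[
s_i(\lambda)=\sprod{\mu_0+\lambda}{\beta_i^\vee}=c_i\sprod\lambda{\alpha_i^\vee}+\sprod{\mu_0}{\beta_i^\vee}.
\]

\emph{Part (1).} Let $q_i$ be an entire function whose zeros are the poles of $M_i$, with multiplicity. By Lemma \ref{lem: EfromM}, the function
\[
f_0(\mu)\prod_{i\in\mathcal I}q_i(\sprod{\mu+\lambda}{\beta_i^\vee})\cdot E(\psi,\mu+\lambda)
\]
is holomorphic for $\mu$ near $\mu_0$ and all $\lambda$. Let $k$ be the order of $\partial$. By Leibniz's rule, multiplication by $\prod_{i\in\mathcal I}q_i(s_i(\lambda))^{k+1}$ makes both \eqref{eq: E} and \eqref{eq: M} entire. Grouping the factors according to $\alpha_i$ defines the functions $q_\alpha$. Their zeros are $\kappa$-admissible by Proposition \ref{prop: size}.

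\emph{Part (2).} Apply Proposition \ref{prop: size} to each $M_i$, $i\in\mathcal I$, with a small multiple of $\eta$, to obtain sets $\Omega^{(i)}$. Let $\Omega$ be the union of their inverse images under the maps $s\mapsto c_is+\sprod{\mu_0}{\beta_i^\vee}$. It is $\eta$-thin.

Suppose that $\sprod\lambda{\alpha^\vee}\notin\Omega$ for all $\alpha\in\Phi_P$. Then $s_i(\lambda)\notin\Omega^{(i)}$ for all $i\in\mathcal I$. Let $r=(2+\abs\lambda)^{-A}$ with $A$ large. On the ball of radius $3r$ about $\mu_0+\lambda$, all the functions $f_0M(w',\cdot)\psi$ are holomorphic and of norm
\[
O\big((2+\abs\lambda)^Ae^{A\abs{\Re\lambda}}\big).
\]
For the element $w$ in \eqref{eq: M}, the same holds without the factor $f_0$.

Lemma \ref{lem: EfromM} bounds $f_0\,\delta(X)E(g,\psi,\cdot)$ on the ball of radius $r$ about $\mu_0+\lambda$. By Cauchy's inequalities, applying $\partial$ costs a factor $O(r^{-k})$, which is polynomial in $\abs\lambda$. Since $\norm g\ge2$, the factor $e^{A\abs{\Re\lambda}}$ can be absorbed in the power of $\norm g$. Both estimates follow.

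\emph{Part (3).} Now let $\varphi$ be arbitrary. Each $q_\alpha$ has $O(T^{\kappa+1})$ zeros of modulus at most $T$, and $\kappa+1$ is not an integer. Replacing $q_\alpha$ by the canonical product with the same zeros, we get $\abs{q_\alpha(s)}\ll\exp(C\abs s^{\kappa+1})$.

Fix $v\in\aaa_P^*$ with $0<\sprod v{\alpha^\vee}\le1$ for all $\alpha\in\Phi_P$. For any $\lambda$, consider the points $u$ of the unit disc such that $\sprod{\lambda+uv}{\alpha^\vee}\in\Omega$ for some $\alpha$. They are covered by discs of total radius $O(\eta)$, uniformly in $\lambda$. If $\eta$ is fixed small enough, some circle $\abs u=r<1$ avoids them all. On this circle part (2) applies. The maximum principle for the entire functions of part (1), restricted to the line $\lambda+\C v$, gives the stated bounds. \qed

\begin{remark}
\begin{enumerate}
\item The proof allows us to replace $d$ by the largest of the numbers $d_\alpha$ attached to the factors $M_i$, $i\in\mathcal I$. In particular, if $P$ is maximal and $\varphi$ is cuspidal, then the order is less than $\dim U_P+1$.
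\item Proposition \ref{prop: count} was used only to fix the value of $\kappa$. Whenever its exponent can be replaced by an arbitrarily small positive number, the same proof gives order at most one for the Eisenstein series themselves. By \cite{FL1} this is the case, for every $\varphi$, for the groups treated there. For general $G$ we have not been able to prove it. By \eqref{eq: weighted}, what is missing is a bound for the number of $z\in\ZZ$ with $\Re z<\abs z^{-\epsilon}$.
\end{enumerate}
\end{remark}

\begin{thebibliography}{MW}

\bibitem[A1]{A1} J. Arthur, \emph{A trace formula for reductive groups. II. Applications of a truncation operator}, Compositio Math. \textbf{40} (1980), 87--121.

\bibitem[A2]{A2} J. Arthur, \emph{Intertwining operators and residues. I. Weighted characters}, J. Funct. Anal. \textbf{84} (1989), 19--84.

\bibitem[BL]{BL} J. Bernstein and E. Lapid, \emph{On the meromorphic continuation of Eisenstein series}, J. Amer. Math. Soc. \textbf{37} (2024); arXiv:1911.02342.

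\bibitem[Bo]{Bo} P. Boisseau, \emph{The fine spectral expansion of the Rankin--Selberg period}, arXiv:2601.02542.

\bibitem[Ch]{Ch} P.-H. Chaudouard, \emph{A spectral expansion for the symmetric space $\GL_n(E)/\GL_n(F)$}, arXiv:2204.06069.

\bibitem[FL1]{FL1} T. Finis and E. Lapid, \emph{On the analytic properties of intertwining operators I: global normalizing factors}, Bull. Iranian Math. Soc. \textbf{43} (2017); arXiv:1603.05475.

\bibitem[FL2]{FL2} T. Finis and E. Lapid, \emph{On the remainder term of the Weyl law for congruence subgroups of Chevalley groups}, Duke Math. J. \textbf{170} (2021); arXiv:1908.06626.

\bibitem[Fr]{Fr} J. Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{31} (1998), 181--279.

\bibitem[GL]{GL} S. Gelbart and E. Lapid, \emph{Lower bounds for $L$-functions at the edge of the critical strip}, Amer. J. Math. \textbf{128} (2006), 619--638.

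\bibitem[GS]{GS} S. Gelbart and F. Shahidi, \emph{Boundedness of automorphic $L$-functions in vertical strips}, J. Amer. Math. Soc. \textbf{14} (2001), 79--107.

\bibitem[Ha]{Ha} W. K. Hayman, \emph{Questions of regularity connected with the Phragm\'en--Lindel\"of principle}, J. Math. Pures Appl. (9) \textbf{35} (1956), 115--126.

\bibitem[IS]{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. (2) \textbf{141} (1995), 301--320.

\bibitem[KS]{KS} A. W. Knapp and E. M. Stein, \emph{Intertwining operators for semisimple groups}, Ann. of Math. (2) \textbf{93} (1971), 489--578; II, Invent. Math. \textbf{60} (1980), 9--84.

\bibitem[La1]{La1} R. P. Langlands, \emph{On the functional equations satisfied by Eisenstein series}, Lecture Notes in Math. 544, Springer, 1976.

\bibitem[La2]{La2} R. P. Langlands, \emph{Euler products}, Yale University Press, 1971.

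\bibitem[Lap]{Lap} E. Lapid, \emph{On the fine spectral expansion of Jacquet's trace formula}, J. Inst. Math. Jussieu \textbf{5} (2006), 263--308.

\bibitem[Ma]{Ma} I. G. Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Ramanujan Institute, Madras, 1971.

\bibitem[MW]{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. 113, Cambridge University Press, 1995.

\bibitem[M1]{M1} W. M\"uller, \emph{The trace class conjecture in the theory of automorphic forms}, Ann. of Math. (2) \textbf{130} (1989), 473--529.

\bibitem[M2]{M2} W. M\"uller, \emph{On the singularities of residual intertwining operators}, Geom. Funct. Anal. \textbf{10} (2000), 1118--1170.

\bibitem[M3]{M3} W. M\"uller, \emph{On the spectral side of the Arthur trace formula}, Geom. Funct. Anal. \textbf{12} (2002); arXiv:math/0210464.

\bibitem[NV]{NV} P. D. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. \textbf{226} (2021), 1--209.

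\bibitem[Se]{Se} A. Selberg, \emph{Remarks on the distribution of poles of Eisenstein series}, Festschrift in honor of I. I. Piatetski-Shapiro, Part II, Israel Math. Conf. Proc. 3, 1990, 251--278.

\end{thebibliography}

\end{document}
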